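# The Jones–Makarov condition is the threshold for conformal removability and for Lusin's condition (N)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jones and Makarov found the sharp condition on the modulus of continuity of a Riemann map that forces the boundary of its image to have zero area. We prove that, for moduli satisfying a Dini-type side condition, the same condition forces the boundary to be conformally removable. This is best possible, and the side condition cannot be omitted. The result follows from a pointwise removability criterion for arbitrary compact sets in $\mathbb R^n$. We also determine exactly which moduli of continuity imply Lusin's condition (N) for $W^{1,n}$ and logarithmic Orlicz–Sobolev maps, answering a question of Koskela, Malý and Zürcher.

## 1. Introduction

Throughout, $n\ge2$. A *modulus* is a nondecreasing function $\psi:(0,\infty)\to(0,\infty)$ with $\psi(0+)=0$. A map $f$ *has modulus* $\psi$ if $|f(x)-f(y)|\le\psi(|x-y|)$. The Jones–Makarov condition is the divergence at $0$ of the integral
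$$\int_0\left(\frac{\log^+(1/\psi(t))}{\log(1/t)}\right)^n\frac{dt}{t}=\infty. \tag{JM$_n$}$$
We use this condition for any nondecreasing function with values in $[0,\infty]$.

A compact set $K\subset\mathbb C$ is *conformally removable* if every homeomorphism of the sphere that is conformal off $K$ is Möbius. A compact set $K\subset\mathbb R^n$ is *$W^{1,n}$-removable* if every continuous function on $\mathbb R^n$ that lies in $W^{1,n}(\mathbb R^n\setminus K)$ lies in $W^{1,n}(\mathbb R^n)$. A set of positive measure is removable in neither sense, by the measurable Riemann mapping theorem and by [Nt1], respectively.

### Previous results

**Area.** Jones and Makarov [JM] proved that $\partial\Omega$ has zero area if the Riemann map onto $\Omega$ has a modulus satisfying (JM$_2$), and that this is sharp. Nieminen [Ni] and Nieminen–Uriarte-Tuero [NU] obtained versions for quasihyperbolic growth conditions and for quasiconformal maps. Kauranen and Koskela [KK] showed that conformality is not needed: $\mathcal H^n(f(\partial\mathbb B^n))=0$ whenever $f\in W^{1,n}(\mathbb B^n,\mathbb R^m)$ has a sufficiently regular modulus satisfying (JM$_n$).

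**Removability.** Applications to dynamics and conformal welding need removability, which is much stronger than zero area. Jones [J] proved it for boundaries of John domains. Jones and Smirnov [JS] proved it when the quasihyperbolic distance $k_\Omega(x_0,\cdot)$ lies in $L^n(\Omega)$, which covers Hölder domains. To our knowledge, the best result in terms of the modulus of the Riemann map is that of Koskela and Nieminen [KN]. It requires
$$\psi(t)\le\exp\big(-C\sqrt{\log(1/t)}\big)\quad\text{with a large constant }C.$$
The range between this bound and (JM$_2$) was undecided. Ntalampekos [Nt2] has recently characterized $W^{1,n}$-removability in terms of extremal distances, but that characterization does not locate the threshold.

**Condition (N).** A map satisfies (N) if it sends Lebesgue null sets to $\mathcal H^n$-null sets. Malý and Martio [MM] proved (N) for Hölder continuous $W^{1,n}$ maps. Koskela, Malý and Zürcher [KMZ] studied maps with
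$$|Df|^n\log^\kappa(e+|Df|)\in L^1_{\rm loc},\qquad 0\le\kappa<n-1, \tag{1.1}$$
and modulus $\exp(-c\log^\alpha(1/t))$. They proved (N) for $\alpha=\frac{n-1-\kappa}{n-1}$ and gave counterexamples for $\alpha<\frac{n-1-\kappa}{n}$. They asked whether the theorem or the example can be improved.

### New results

Put $\psi^*(t)=\int_0^t\psi(s)\,ds/s$, and consider the side condition
$$\int_0^1\psi(t)^\theta\,\frac{dt}t<\infty\quad\text{for some }\theta\in(0,1). \tag{D}$$
It holds as soon as $\psi(t)=O(\log^{-1-\varepsilon}(1/t))$. It gives $\psi^*\le C\psi^{1-\theta}$ near $0$, so under (D) the condition (JM$_n$) passes from $\psi$ to $\psi^*$.

**Theorem A.** *Let $\psi$ be a modulus satisfying (D). The following are equivalent.*

1. *$\psi$ satisfies (JM$_2$).*
2. *For every conformal map $\phi$ of the unit disc with modulus $\psi$, the set $\partial\phi(\mathbb D)$ is conformally removable.*
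3. *For every such $\phi$, the set $\partial\phi(\mathbb D)$ is $W^{1,2}$-removable.*

*More generally, let $\phi:\mathbb B^n\to\Omega\subset\mathbb R^n$ be quasiconformal, with any modulus $\psi$ such that $\psi^*$ satisfies (JM$_n$). Then $\partial\Omega$ is $W^{1,n}$-removable and removable for quasiconformal maps.*

For example, the modulus $\exp\big(-c\sqrt{\log(1/t)/(\log\log(1/t))^{a}}\big)$ forces removability exactly when $a\le1$, whatever $c>0$ is. In this range $k_\Omega$ need not lie in any $L^p$ (Remark 5.2), so the $L^n$ criterion of [JS] does not apply. Proposition 6.1 shows that (D) cannot be omitted.

Theorem A follows from a criterion with no uniformity assumptions. Let $K\subset\mathbb R^n$ be compact and $\delta(x)=\operatorname{dist}(x,K)$. Call a sequence $(d_j)$ in $[0,\infty]$ *fast* if every tail of the series
$$\sum_j\Big(\frac{\log^+(1/d_j)}{j}\Big)^n$$
is infinite. Call $z\in K$ *rapidly accessible* if there are points $x_j\notin K$ such that $|x_{j+1}-x_j|\le\frac12\delta(x_j)$ for all $j$, and the sequence $D_j=\sum_{i\ge j}|x_i-z|$ is fast. This forces $D_j\to0$.

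**Theorem B.** *Suppose that every point of $K$, outside a set of $\sigma$-finite $\mathcal H^{n-1}$-measure, is rapidly accessible. Then $|K|=0$, and $K$ is $W^{1,n}$-removable and removable for quasiconformal maps. If $n=2$, then $K$ is conformally removable.*

For general domains this gives the sharp growth condition on the quasihyperbolic metric $k_\Omega$, which is the path metric with density $1/\delta$ for $K=\partial\Omega$.

**Theorem C.** *Let $\Phi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\Phi(r)=O(e^{\theta r})$ for some $\theta\in(0,\frac12)$. Consider the bounded domains $\Omega\subset\mathbb R^n$ that satisfy*
$$k_\Omega(x_0,x)\le C\,\Phi\big(\log^+(1/\delta(x))\big),\qquad x\in\Omega,$$
*for some $x_0$ and $C$. All of them have $W^{1,n}$-removable boundary if and only if $\int_1^\infty(r/\Phi(r))^{n-1}dr=\infty$. In that case the boundaries are also removable for quasiconformal maps.*

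Let (JM$_{n,\kappa}$) denote (JM$_n$) with the extra factor $\log^\kappa(1/t)$ in the integrand. Sobolev maps are taken to be precisely represented: $f(x)$ is the limit of the averages $f_{B(x,r)}$ whenever that limit exists. Put
$$\omega_x(r)=\sup_{s\le r}\frac1{|B(x,s)|}\int_{B(x,s)}|f-f(x)|.$$

**Theorem D.** *Let $U\subset\mathbb R^n$ be open and let $f\in W^{1,1}_{\rm loc}(U,\mathbb R^m)$ satisfy (1.1). Let $Z_f$ be the set of $x$ for which $\omega_x$ fails (JM$_{n,\kappa}$).*

*(a) The map $f$ satisfies (N) on $U\setminus Z_f$. In particular, it satisfies (N) on $U$ if it has a modulus satisfying (JM$_{n,\kappa}$).*

*(b) If $\psi$ is a modulus and $\psi^*$ satisfies (JM$_{n,\kappa}$), then $Z_f$ is null for the Hausdorff measure with gauge $\psi^n$.*

*(c) If a modulus $\psi$ fails (JM$_{n,\kappa}$), then some map $\mathbb R^n\to\mathbb R^n$ with modulus $\psi$ satisfies (1.1) and sends a compact null set onto a cube. This map fails (N) off every set of zero $\mathcal H^{\psi^n}$-measure.*

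Parts (a) and (c) characterize the moduli that imply (N), with no regularity assumption. The critical exponent in [KMZ] is therefore $\alpha=(n-1-\kappa)/n$, and (N) holds at that exponent. The case $\kappa=0$ extends the theorem of [KK] from the sphere to all null sets and all moduli. (To recover that theorem, extend $f$ across the sphere by reflection.)

### Method

All the positive results rest on a theorem about chains of balls, proved in Section 2. Chains of averages and the counting of good annuli come from [KK] and [KR]. We add a martingale argument that lets the rate of approach vary from point to point.

For removability we use absolute continuity on lines, as in [JS], but we do not sum over shadows. Instead we apply the chain theorem to the map $z\mapsto(z_1,\dots,z_{n-1},u(z))$, where $u$ is the function to be extended. Although $u$ has no prescribed modulus of continuity, on almost every line it inherits a rate of convergence from the geometry of $K$.

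## 2. Chains of balls

Put $\beta=\frac{n-1}{n-1-\kappa}\ge1$, so that $(\beta-1)(n-1)=\beta\kappa$. In statements about removability, $\kappa=0$ and $\beta=1$. We record three elementary facts.

**(F1)** If $(D_j)$ is fast and $d_j\le CD_j^\varepsilon$ for large $j$, where $\varepsilon>0$, then $(d_j)$ is fast. This holds because $\sum j^{-n}<\infty$. Deleting finitely many terms also preserves fastness.

**(F2)** The substitution $t=e^{-s^\beta}$ turns (JM$_{n,\kappa}$) into $\int^\infty(\alpha(s)/s)^n\,ds=\infty$, where $\alpha(s)=\log^+(1/\psi(e^{-s^\beta}))$ is nondecreasing. Divergence is unaffected by replacing $\alpha(s)$ with $\alpha(cs)$. Hence the condition passes from $\psi$ to $C\psi(Ct)^\varepsilon$. It also implies that $\psi(Cq^{j^\beta})$ is fast for all $C>0$ and $0<q<1$.

**(F3)** Let $\Phi\ge1$ be nondecreasing, and suppose $\alpha\ge0$ satisfies $\alpha(s)\ge r$ whenever $s>\Phi(r)$. By Fubini's theorem,
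$$\int_1^\infty\Big(\frac{\alpha(s)}s\Big)^nds\ge\int_0^\infty nr^{n-1}\int_{\Phi(r)}^\infty\frac{ds}{s^n}\,dr\ge\int_0^\infty\Big(\frac r{\Phi(r)}\Big)^{n-1}dr.$$

Let $V$ be a countable set, with a centre $y_v\in\mathbb R^m$ and a radius $a_v\ge0$ for each $v\in V$. A *chain to $y$* is a sequence $v_1,v_2,\dots$ in $V$, with repetitions allowed, such that
$$|y_{v_{j+1}}-y_{v_j}|\le a_{v_j}+a_{v_{j+1}}\quad\text{and}\quad y_{v_j}\to y.$$
The chain is *fast* if the sequence $|y-y_{v_j}|$ is fast.

**Theorem 2.1.** *If $\sum_va_v^n<\infty$, then the set of limits of fast chains has zero $\mathcal H^n$-measure.*

*Proof.* **Step 1: definitions.** Let $\mathcal D_k$ be the family of half-open dyadic cubes of side $2^{-k}$ in $\mathbb R^m$. For $k,i\ge0$, let $G_{k,i}$ be the union of those $Q\in\mathcal D_k$ for which
$$\sum\big\{a_v:\ \operatorname{dist}(y_v,Q)\le2^{1-k},\ \ 2^{-k-i-5}\le a_v\le2^{-k}\big\}\ge2^{-k-3}. \tag{2.1}$$

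For $p\ge1$ write $N=2^p$. When $p$ is fixed, $k$ ranges over the integers in $[N,2N)$. Let $i_p(y)$ be the least $i\in\{0,\dots,2p\}$ such that $y\in G_{k,i}$ for at least $N/2$ values of $k$. Put
$$X_p(y)=N\,2^{-(n-1)i_p(y)},$$
with $X_p(y)=0$ if there is no such $i$. Each $X_p$ is a Borel function.

**Step 2: $\sum_pX_p(y)<\infty$ for $\mathcal H^n$-almost every $y$.** Suppose not. By Frostman's lemma [Ma, Theorem 8.8], the Borel set $\{\sum X_p=\infty\}$ carries a probability measure $\mu$ with $\mu(\overline B(y,r))\le Cr^n$ for all $y,r$. We get a contradiction by proving
$$\sum_p\int\min(1,X_p)\,d\mu<\infty. \tag{2.2}$$

Fix $p$. The sets $A_i=\{i_p=i\}$ are disjoint. Let $\rho_{i,l}=\mathbb E_\mu[1_{A_i}\mid\mathcal D_l]$, which is a martingale in $l\ge0$. Put
$$W=2p+6,\qquad k'=W\lfloor k/W\rfloor,\qquad M_i=\sum_k\int_{G_{k,i}}\rho_{i,k'}\,d\mu.$$
Orthogonality of martingale differences gives
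$$\sum_k\|\rho_{i,k}-\rho_{i,k'}\|_{L^2(\mu)}^2\le W\sum_{l\ge0}\|\rho_{i,l+1}-\rho_{i,l}\|^2_{L^2(\mu)}\le W\mu(A_i).$$
Since $G_{k,i}$ is a union of cubes of $\mathcal D_k$, the Cauchy–Schwarz inequality yields
$$\frac N2\mu(A_i)\le\sum_k\mu(A_i\cap G_{k,i})=\sum_k\int_{G_{k,i}}\rho_{i,k}\,d\mu\le M_i+\sqrt{NW\mu(A_i)}.$$
The square root is at most $\frac N4\mu(A_i)+W$. So $N\mu(A_i)\le4M_i+4W$, and therefore
$$\int\min(1,X_p)\,d\mu\le4\sum_i2^{-(n-1)i}M_i+\frac{4W^2}N. \tag{2.3}$$

It remains to estimate $M_i$. With $c=2+\sqrt m$, definition (2.1) gives
$$1_{G_{k,i}}\le2^{k+3}\sum_{v:\ 2^{-k-i-5}\le a_v\le2^{-k}}a_v\,1_{\overline B(y_v,c2^{-k})}. \tag{2.4}$$
Only indices in $V_p=\{v:2^{-2N-2p-5}\le a_v\le2^{-N}\}$ occur here. Each $v$ belongs to at most four of the sets $V_p$.

Fix $v\in V_p$. The values of $k$ for which $v$ occurs in (2.4), for some $i$, lie among $W$ consecutive integers. So they give at most two values of $k'$. Let $\mathcal N_v$ consist of the cubes $Q\in\mathcal D_{k'}$, for these values of $k'$, that meet $\overline B(y_v,c2^{-k'})$ and have $\mu(Q)>0$. Then $\#\mathcal N_v\le C(m)$. Put
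$$\sigma_{i,v}=\sum_{Q\in\mathcal N_v}\frac{\mu(A_i\cap Q)}{\mu(Q)}.$$
The family $\mathcal N_v$ does not depend on $i$, and the $A_i$ are disjoint, so $\sum_i\sigma_{i,v}\le C(m)$. Also $\rho_{i,k'}\le\sigma_{i,v}$ holds $\mu$-a.e. on $\overline B(y_v,c2^{-k})$ whenever $v$ occurs in (2.4). Hence
$$M_i\le C\sum_{v\in V_p}\sigma_{i,v}\,a_v\sum_{k:\ 2^{-k}\le2^{i+5}a_v}2^{-k(n-1)}\le C\,2^{(n-1)i}\sum_{v\in V_p}\sigma_{i,v}\,a_v^n.$$
The right side of (2.3) is thus at most $C\sum_{v\in V_p}a_v^n+4(2p+6)^22^{-p}$. Summing over $p$ proves (2.2).

**Step 3: chains.** Let $y$ be a point such that

- $y$ is not a centre,
- $|y-y_v|\le4a_v$ for only finitely many $v$, and
- $\sum_pX_p(y)<\infty$.

By Step 2 and the convergence of $\sum a_v^n$, these conditions hold for $\mathcal H^n$-almost every $y$. We show that no chain $(v_j)$ to $y$ is fast.

Put $d_j=|y-y_{v_j}|>0$. Since $d_j\to0$, each index occurs only finitely often in the chain. So there is $j_0$ with $a_{v_j}\le d_j/4$ for $j\ge j_0$. Put $I_j=[d_j-a_{v_j},d_j+a_{v_j}]$. Consecutive intervals $I_j$ intersect.

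Let $T_p$ be the first $j\ge j_0$ with $d_j\le2^{-2N}$. Then $T_p\to\infty$. For large $p$, the intervals $I_j$ with $j_0\le j\le T_p$ cover $[2^{-2N},2^{-N}]$. Let $U_k\subset V$ be the set of those $v_j$, with $j_0\le j\le T_p$, for which $I_j$ meets $[2^{-k-1},2^{-k}]$. Every $v\in U_k$ has $|y-y_v|\le2^{1-k}$ and $a_v\le2^{-k}$. Moreover,
$$\sum_{v\in U_k}a_v\ge2^{-k-2},\qquad\sum_k\#U_k\le2T_p.$$
The second inequality holds because the endpoints of $I_j$ have ratio at most $5/3$.

Suppose $T_p\le2^iN$ with $0\le i\le2p$. Then $\#U_k\le2^{i+2}$ for at least $N/2$ values of $k$. For each such $k$, the radii smaller than $2^{-k-i-5}$ contribute at most $2^{-k-3}$ to $\sum_{U_k}a_v$, so $y\in G_{k,i}$. It follows that $X_p(y)\ge N2^{-(n-1)i}$.

If such an $i$ exists, take the least one. For large $p$ it is not $0$, because $X_p(y)<1$. Hence $T_p>2^{i-1}N$, and $N^nT_p^{1-n}\le2^{n-1}X_p(y)$. If no such $i$ exists, then $T_p>4^pN$ and $N^nT_p^{1-n}\le2^{-p}$. We conclude that $\sum_p2^{pn}T_p^{1-n}<\infty$.

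Finally, for $T_p\le j<T_{p+1}$ we have $\log^+(1/d_j)\le2^{p+2}$. Therefore
$$\sum_{j\ge T_1}\Big(\frac{\log^+(1/d_j)}j\Big)^n\le C\sum_p2^{pn}T_p^{1-n}<\infty.\qquad\blacksquare$$

## 3. Removability

### Proof of Theorem B

**Step 1: a Whitney net.** Choose a maximal set of points $\xi\notin K$ for which the balls $B(\xi,\delta(\xi)/100)$ are disjoint. By maximality, each $x\notin K$ has a net point $\xi$ with
$$|x-\xi|\le\tfrac1{49}\min(\delta(x),\delta(\xi)).$$
Let $V$ be the set of net points with $\delta(\xi)\le1$. Comparing volumes shows that $\sum_V\delta(\xi)^n<\infty$, and that the balls $B_\xi=B(\xi,\frac34\delta(\xi))$ have bounded overlap.

Let $z$ be rapidly accessible through $(x_j)$, and choose such a net point $\xi_j$ for each $x_j$. After discarding finitely many terms, we may assume $\xi_j\in V$ and $D_j\le1$ for all $j$. The numbers $\delta(\xi_j)$ and $\delta(\xi_{j+1})$ are comparable, and
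$$|x_{j+1}-\xi_j|\le\tfrac{26}{49}\delta(\xi_j),\qquad|x_{j+1}-\xi_{j+1}|\le\tfrac1{49}\delta(\xi_{j+1}),\qquad|\xi_j-z|\le2|x_j-z|. \tag{3.1}$$
Thus $(\xi_j)$ is a fast chain to $z$ for the centres $\xi$ and radii $\delta(\xi)$. Theorem 2.1 gives $|K|=0$.

Now let $u$ be continuous on $\mathbb R^n$ and in $W^{1,n}(\mathbb R^n\setminus K)$. Let $u_\xi$ be its average over $B_\xi$. By (3.1), the intersection of $B_{\xi_j}$ and $B_{\xi_{j+1}}$ contains a ball of comparable radius. The Poincaré inequality therefore gives
$$|u_{\xi_{j+1}}-u_{\xi_j}|\le b_{\xi_j}+b_{\xi_{j+1}},\qquad\text{where } b_\xi=C(n)\|\nabla u\|_{L^n(B_\xi)}.$$
By bounded overlap, $\sum_Vb_\xi^n<\infty$.

The intervals $[u_{\xi_i}-b_{\xi_i},u_{\xi_i}+b_{\xi_i}]$, $i\ge j$, have connected union. By continuity, $u_{\xi_i}\to u(z)$. Hence
$$|u(z)-u_{\xi_j}|\le2\sum_{\xi\in\{\xi_i\,:\,i\ge j\}}b_\xi, \tag{3.2}$$
where each net point is counted once.

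**Step 2: $u$ inherits a rate on almost every line.** Let $\pi:\mathbb R^n\to\mathbb R^{n-1}$ drop the last coordinate. For $t\in\mathbb R^{n-1}$ and integers $l\ge0$, put
$$h_l(t)=\sum_{\xi\in V}b_\xi\,1_{\{|t-\pi\xi|<2^{-l}b_\xi\}},\qquad H=\sum_{l\ge0}2^{l/2}h_l.$$
Then $\int h_l=C2^{-l(n-1)}\sum b_\xi^n$. So $H$ is integrable, and hence finite almost everywhere.

Let $z$ be as in Step 1, with $H(\pi z)<\infty$. Each $\xi=\xi_i$ in (3.2) satisfies at least one of
$$b_\xi\le2^l|\xi-z|\le2^{l+1}|x_i-z|,\qquad|\pi z-\pi\xi|<2^{-l}b_\xi.$$
The sum in (3.2) is therefore at most $2^{l+1}D_j+2^{-l/2}H(\pi z)$, for every $l\ge0$. Choosing $l$ with $2^l\le D_j^{-2/3}<2^{l+1}$ gives
$$|u(z)-u_{\xi_j}|\le4\big(1+H(\pi z)\big)D_j^{1/3}. \tag{3.3}$$

**Step 3: a second use of the chain theorem.** Take the centres $(\pi\xi,u_\xi)\in\mathbb R^n$ and the radii $\delta(\xi)+b_\xi$, for $\xi\in V$. By (3.1), (3.3) and (F1), the sequence $(\xi_j)$ is a fast chain to $(\pi z,u(z))$. By Theorem 2.1, the set
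$$\{(\pi z,u(z)):\ z\text{ rapidly accessible},\ H(\pi z)<\infty\}$$
is Lebesgue null in $\mathbb R^n$. A set of $\sigma$-finite $\mathcal H^{n-1}$-measure meets almost every line $\pi^{-1}(t)$ in a countable set [Ma, Theorem 7.7]. Fubini's theorem now gives
$$|u(K\cap\pi^{-1}(t))|=0\quad\text{for almost every }t. \tag{3.4}$$

**Step 4: conclusion.** On almost every line $\pi^{-1}(t)$, (3.4) holds and $u$ is locally absolutely continuous off $K$, with derivative in $L^n$. For each segment $I$ of such a line,
$$\operatorname{osc}_Iu=|u(I)|\le|u(I\cap K)|+|u(I\setminus K)|\le\int_{I\setminus K}|\partial_nu|.$$
So $u$ is absolutely continuous on every segment of that line. The same argument applies in each coordinate direction. As $|K|=0$, we get $u\in W^{1,n}(\mathbb R^n)$.

Finally, let $F$ be a homeomorphism of an open set $U$ into $\mathbb R^n$ that is quasiconformal off $K$, with $|DF|^n\le K_0J_F$ there. For $U'\Subset U$ we have $\int_{U'\setminus K}|DF|^n\le K_0|F(U')|<\infty$. Apply what we have proved to the components of $F$ multiplied by cutoff functions. This gives $F\in W^{1,n}_{\rm loc}(U)$. Since $|K|=0$, the map $F$ is quasiconformal in $U$ with the same constant. The case $n=2$, $K_0=1$ gives conformal removability. $\blacksquare$

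### Sufficiency in Theorem A

It is enough to prove the last assertion of the theorem. The map $\phi$ extends continuously to the closed ball, and each $z\in\partial\Omega$ equals $\phi(\zeta)$ for some $\zeta$ with $|\zeta|=1$. By the local distortion theorem for quasiconformal maps [V, Theorem 18.1], there is $q\in(0,1)$ such that
$$|x'-x|\le(1-q)(1-|x|)\quad\Longrightarrow\quad|\phi(x')-\phi(x)|\le\tfrac12\delta(\phi(x)).$$
The points $x_j=\phi((1-q^j)\zeta)$ thus satisfy $|x_{j+1}-x_j|\le\frac12\delta(x_j)$. Also
$$D_j\le\sum_{i\ge j}\psi(q^i)\le C\psi^*(q^{j-1}).$$
By (F1) and (F2), the point $z$ is rapidly accessible, and Theorem B applies. $\blacksquare$

### Sufficiency in Theorem C

Absorb the constant $C\ge1$ into $\Phi$, and put $\eta(s)=\sup\{\delta(x):k_\Omega(x_0,x)\ge s\}$. This function is positive and nonincreasing, and $\eta(s)\le Cs^{-1/\theta}$. Also $\eta(s)\le e^{-r}$ when $s>\Phi(r)$. By (F3), the sequence $\eta(j/3)$ is fast.

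Let $z\in\partial\Omega$ and take $z_l\in\Omega$ with $z_l\to z$. Let $\gamma_l$ be a quasihyperbolic geodesic from $x_0$ to $z_l$, parametrized by quasihyperbolic length. Such geodesics exist [GO], and their lengths tend to infinity. We have $|\gamma_l'(s)|=\delta(\gamma_l(s))\le\eta(s)$ almost everywhere, and $\log\delta(\gamma_l(s))$ is $1$-Lipschitz in $s$.

Along a subsequence, $x_j=\lim_l\gamma_l(j/3)$ exists in $\Omega$ for every $j$. These points satisfy
$$|x_{j+1}-x_j|\le(e^{1/3}-1)\delta(x_j)\le\tfrac12\delta(x_j),\qquad|x_j-z|\le\int_{j/3}^\infty\eta(s)\,ds.$$
Choose $\varepsilon>0$ with $(1-\varepsilon)/\theta>2$. For $j\ge1$,
$$D_j\le\int_{j/3}^\infty3s\,\eta(s)\,ds\le C\eta(j/3)^\varepsilon.$$
So $z$ is rapidly accessible, and Theorem B applies. $\blacksquare$

## 4. Condition (N): proof of Theorem D(a) and (b)

Both statements are local. Since $f\in L^q_{\rm loc}$ for all $q<\infty$, multiplying $f$ by a cutoff function preserves (1.1). So we may assume that $U=\mathbb R^n$ and that $f$ has compact support.

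**Proof of (a).** Let $|E|=0$. Choose decreasing open sets $O_i\supset E$ with $|O_i|\le2^{-i}$, and put $g=|Df|+\sum_{i\ge1}1_{O_i}$. Then $\int g^n\log^\kappa(e+g)<\infty$. The averages $g_Q$ tend to infinity as dyadic cubes $Q$ shrink to any point of $E$.

For $l\ge1$, let $\mathcal S_l$ be the Calderón–Zygmund family of maximal dyadic cubes with $g_Q>2^l$. By Hölder's inequality, their side lengths satisfy $\ell(Q)\le2^{-l}\|g\|_n$. The weak-type estimate $\sum_{Q\in\mathcal S_l}|Q|\le2^{1-l}\int_{\{g>2^{l-1}\}}g$ gives
$$\sum_{l\ge1}l^\kappa2^{ln}\sum_{Q\in\mathcal S_l}|Q|\le C\int g^n\log^\kappa(e+g)<\infty. \tag{4.1}$$

Each $x\in E$ lies in exactly one cube $P_l=P_l(x)$ of $\mathcal S_l$, and $P_{l+1}\subset P_l$. A dyadic cube $Q$ with $P_{l+1}\subsetneq Q\subset P_l$ has $g_Q\le2^{l+1}$. By the Poincaré inequality, $|f_{Q'}-f_Q|\le C2^l\ell(Q)$ for each child $Q'$ of such a cube. Summing a geometric series gives
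$$|f_{P_{l+1}}-f_{P_l}|\le C2^l\ell(P_l). \tag{4.2}$$

Put $l_j=\lceil j^\beta\rceil$, so that $(l_{j+1}-l_j)^{n-1}\le Cl_j^\kappa$. Let $V$ be the set of pairs $v=(j,Q)$ with $Q\in\mathcal S_{l_j}$. Define
$$y_v=f_Q,\qquad a_v^n=C_1\sum_{l_j\le l<l_{j+1}}l^\kappa2^{ln}\sum_{P\in\mathcal S_l,\ P\subset Q}|P|.$$
By (4.1), $\sum a_v^n<\infty$.

For $x\in E$ put $v_j=(j,P_{l_j}(x))$. If $C_1$ is large enough, then (4.2) and Hölder's inequality give $|y_{v_{j+1}}-y_{v_j}|\le a_{v_j}$. Furthermore,
$$|f(x)-y_{v_j}|\le C\omega_x\big(\sqrt n\,\ell(P_{l_j})\big)\le C\omega_x\big(C2^{-j^\beta}\big).$$
If $x\notin Z_f$, then by (F2) the right side is fast. It is also nonincreasing, so it tends to zero. Thus every point of $f(E\setminus Z_f)$ is the limit of a fast chain. Theorem 2.1 gives $\mathcal H^n(f(E\setminus Z_f))=0$. $\blacksquare$

**Proof of (b).** Let $Z$ be the set of $x$ with
$$\limsup_{r\to0}\ \psi(10r)^{-n}\int_{B(x,r)}|Df|^n=\infty.$$
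For any $M$, the $5r$-covering lemma covers $Z$ by arbitrarily small balls $B(x_i,5r_i)$ with $\sum\psi(10r_i)^n\le M^{-1}\int|Df|^n$. Hence $\mathcal H^{\psi^n}(Z)=0$.

For $x\notin Z$ and small $r$, the Poincaré inequality bounds the mean oscillation of $f$ on $B(x,r)$ by $C_x\psi(10r)$. Telescoping over the radii $2^{-i}r$ shows that the averages converge to $f(x)$ and that $\omega_x(r)\le C_x\psi^*(20r)$. By (F2), $x\notin Z_f$. So $Z_f\subset Z$. $\blacksquare$

## 5. Sharpness

The constructions below are of known types; compare [JM], [Ni], [NU], [MM] and [KMZ]. We give them in full because we do not assume that $\psi$ or $\Phi$ is regular.

**Lemma 5.1.** *Let $\Phi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\int_1^\infty(r/\Phi(r))^{n-1}dr<\infty$. There is a nondecreasing sequence with $2\le\lambda_k\le2k^2$ such that*
$$\sum_k\lambda_k^{1-n}<\infty,\qquad L_k:=\lambda_1+\dots+\lambda_k=o(\Phi(k/2)).$$

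*Proof.* Put $\tau_p=\Phi(2^{p-1})$. By monotonicity, $\sum_{p\ge0}2^{pn}\tau_p^{1-n}<\infty$. Choose positive numbers $m_p\to\infty$ with $\sum m_p2^{pn}\tau_p^{1-n}<\infty$. For $2^p\le k<2^{p+1}$, define $\tilde\lambda_k$ by
$$\tilde\lambda_k^{1-n}=\sum_{q\ge p}m_q(2^q/\tau_q)^{n-1}.$$
Then $\tilde\lambda_k$ is nondecreasing and tends to infinity. Changing the order of summation gives $\sum\tilde\lambda_k^{1-n}<\infty$. The term $q=p$ gives $k\tilde\lambda_k\le2m_p^{-1/(n-1)}\Phi(k/2)$. Take $\lambda_k=\max(2,\min(\tilde\lambda_k,2k^2))$ and use $L_k\le k\lambda_k$. $\blacksquare$

Suppose a modulus $\psi$ fails (JM$_{n,\kappa}$). By (F2) and (F3), the lemma applies to
$$\Phi(r)=\inf\{s\ge1:\psi(e^{-s^\beta})<e^{-r}\}.$$
For any $M\ge1$, put $t_k=\exp(-(ML_{k+1})^\beta)$. For large $k$ we have $ML_{k+2}<\Phi((k+2)/2)$, and so $\psi(t_{k+1})\ge e^{-1-k/2}$. Considering $t_{k+1}<|x-y|\le t_k$, we obtain the following test.

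$(\ast)$ *If $f$ is bounded and $|f(x)-f(y)|\le Ce^{-k/2}$ whenever $|x-y|\le t_k$, then a small positive multiple of $f$ has modulus $\psi$.*

### Necessity in Theorem A

Let $n=2$, suppose $\psi$ fails (JM$_2$), and take $\lambda_k$ as above.

Start from the closed unit square, which is of generation $0$. From each square $S$ of generation $k-1$, of side $s_{k-1}$, remove the central cross whose arms have width $s_{k-1}/\lambda_k$. This leaves four closed squares of generation $k$. The resulting Cantor set $F$ has area $\prod(1-1/\lambda_k)^2>0$.

Let $X_S$ be the interior of the cross removed from $S$. If $S$ is not the initial square, then one vertical side of $S$ borders the cross of its parent. Let $e_S$ be the open segment in which $X_S$ ends on that side. Let $\Omega$ be the union of all the sets $X_S$ and $e_S$. It consists of disjoint crosses glued along segments in the pattern of a tree, so it is a simply connected domain. Its boundary contains $F$ and is therefore not removable in either sense.

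Let $w_0$ be the centre of the initial square. We claim that, for $k\ge1$,
$$w\in\Omega,\ \ \delta(w)\ge2^{-k}\quad\Longrightarrow\quad k_\Omega(w_0,w)\le CL_{k+1}. \tag{5.1}$$
Indeed, $w\in\overline{X_S}$ for some $S$ of generation $l$. The corners of $S$ lie in $F$, so $l\le k$. Join $w$ to $w_0$ in three stages.

1. Choose a square of side $s_l/\lambda_{l+1}$ that contains $w$ and lies in one of the two rectangles forming $\overline{X_S}$. Go straight from $w$ to its centre. At distance $t$ from $w$ we have $\delta\ge\max(\delta(w)-t,\,t/\sqrt2)$, so the quasihyperbolic length is at most $Ck$.
2. Follow the midline to the centre of $S$. This has length at most $C\lambda_{l+1}$.
3. Pass from the centre of each square of generation $i\le l$ to the centre of its parent, horizontally through the gluing segment and then vertically. Each such passage has length at most $C\lambda_{i+1}$.

This proves (5.1).

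Let $\phi:\mathbb D\to\Omega$ be conformal with $\phi(0)=w_0$. The Schwarz lemma gives $\log\frac1{1-|x|}\le2k_\Omega(w_0,\phi(x))$. Take $M$ large in the definition of $t_k$. By (5.1) and Koebe's theorem,
$$(1-|x|)|\phi'(x)|\le4\delta(\phi(x))\le4\cdot2^{-k}\qquad\text{when }1-|x|\le t_k.$$
The variation of $\phi$ along any radius in $\{|x|\ge1-t_k\}$ is thus at most
$$4M\sum_{i\ge k}2^{-i}\lambda_{i+2}\le Ce^{-k/2}.$$
By the maximum principle, $|\phi'|\le4\cdot2^{-k}/t_k$ on the disc $\{|x|\le1-t_k\}$. Replacing $x$ and $y$ by their nearest points in this disc, we see that $\phi$ passes the test $(\ast)$. So a multiple of $\phi$ has modulus $\psi$, and statements 2 and 3 of Theorem A fail. $\blacksquare$

**Remark 5.2.** Run the same construction with $\lambda_k=2+k\log k$. By (5.1) and Theorem C, the boundary is now removable. The crosses of generation $k$ have total area comparable to $1/(k\log^3k)$, and $k_\Omega(w_0,\cdot)\ge ck$ on them for large $k$. Hence $k_\Omega(w_0,\cdot)\notin L^p(\Omega)$ for every $p>0$.

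### Necessity in Theorem C

Suppose the integral converges, and take $\lambda_k$ from Lemma 5.1. Join the centre of each dyadic subcube of $[0,1]^n$ of generation $k\ge1$ to the centre of its parent by a segment. Take the open neighbourhood of this segment of radius $c2^{-k}/\lambda_k$, where $c<1$. Let $\Omega$ be the union of these tubes.

Then $\Omega$ is a dense subdomain of $(0,1)^n$, and $|\Omega|\le Cc^{n-1}\sum\lambda_k^{1-n}<1$ for small $c$. So $|\partial\Omega|>0$, and $\partial\Omega$ is not $W^{1,n}$-removable.

Given $x\in\Omega$, let $k\ge1$ be the least integer with $\sqrt n\,2^{-k}\le\delta(x)$. Some centre of generation $k$ lies within $\delta(x)/2$ of $x$. Following the segments from there to the centre $x_0$ of the unit cube gives
$$k_\Omega(x_0,x)\le1+CL_k\le C\Phi(k/2).$$
For large $k$ we have $k/2\le\log(1/\delta(x))$, and for bounded $k$ we use $\Phi\ge1$. So $\Omega$ satisfies the growth condition. $\blacksquare$

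### Proof of Theorem D(c)

Take the sequence $\lambda_k$ associated with $\psi$, and put $\Lambda_k=\lambda_kL_k^{\beta-1}$. Fix $c>0$ such that an open unit ball contains $2^n$ disjoint closed balls of radius $c$. Define
$$r_0=1,\qquad R_k=cr_{k-1},\qquad r_k=R_ke^{-\Lambda_k}.$$
Then $r_k\le e^{-2}r_{k-1}$ and $\log(1/r_k)\le CL_k^\beta$.

For a dyadic subcube $Q$ of $Q_0=[0,1]^n$, let $c_Q$ be its centre and $\hat Q$ its parent. Choose points $x_Q$ inductively, starting from $x_{Q_0}=0$. For the cubes of generation $k$, we require the balls $\overline B(x_Q,R_k)$ to be disjoint and to lie in $B(x_{\hat Q},r_{k-1})$. Put
$$f=c_{Q_0}+\sum_{k\ge1}f_k,\qquad f_k(x)=\sum_{Q\text{ of generation }k}(c_Q-c_{\hat Q})\min\Big(1,\ \frac1{\Lambda_k}\log^+\frac{R_k}{|x-x_Q|}\Big).$$

We have $|f_k|\le C2^{-k}$ and $|Df_k|\le C2^{-k}/r_k$. The derivatives $Df_k$ have disjoint supports, and
$$\int|Df_k|^n\log^\kappa(e+|Df_k|)\le C\Lambda_k^{1-n}L_k^{\beta\kappa}=C\lambda_k^{1-n}.$$
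So $f$ is a continuous Sobolev map satisfying (1.1).

The sum $f_1+\dots+f_k$ has Lipschitz constant at most $C2^{-k}/r_k$. Hence $|f(x)-f(y)|\le C2^{-k}$ when $|x-y|\le r_k$. Since $t_k\le r_k$ for large $M$, the test $(\ast)$ shows that a multiple of $f$ has modulus $\psi$.

The compact set $E=\bigcap_k\bigcup_{Q\text{ of generation }k}\overline B(x_Q,r_k)$ is null, because $2^{k}r_k\to0$. Each nested sequence of dyadic cubes determines a point of $E$, which $f$ sends to the limit of their centres. So $f(E)=[0,1]^n$.

Finally, a map with modulus $\psi$ sends every set $Z$ with $\mathcal H^{\psi^n}(Z)=0$ to a null set. For such $Z$, the image of $E\setminus Z$ therefore has positive measure. $\blacksquare$

## 6. The side condition cannot be omitted

By Theorem D(a) and reflection, (JM$_2$) implies zero area for every modulus. For removability this fails.

**Proposition 6.1.** *There is a conformal map of $\mathbb D$ onto a Jordan domain whose modulus of continuity satisfies (JM$_2$) and whose boundary curve is not conformally removable.*

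*Proof.* An orientation-preserving circle homeomorphism $h$ is *log-singular* if there is a Borel set $E\subset\mathbb T$ such that $E$ and $h(\mathbb T\setminus E)$ have zero logarithmic capacity. We use two known results.

- Bishop [B]: log-singular homeomorphisms exist, and each is the conformal welding of a non-removable Jordan curve. Two curves with the same welding differ by a homeomorphism of the sphere that is conformal off the curve. So every curve with log-singular welding is non-removable.
- Radó's theorem [P, Theorem 2.11]: if parametrized Jordan curves converge uniformly to a Jordan curve, then their normalized Riemann maps converge uniformly.

Let $X$ be the set of functions in the disc algebra that are injective on $\overline{\mathbb D}$. It is a $G_\delta$ subset of a Banach space, and hence a Baire space. By Radó's theorem applied to the exterior domain, the welding $h_\phi$ depends continuously on $\phi\in X$. Let $Y$ be the set of $\phi\in X$ for which $h_\phi$ is log-singular.

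*The set $Y$ is a $G_\delta$.* A homeomorphism $h$ is log-singular if and only if, for each $\varepsilon>0$, the circle is a union of closed sets $E_\varepsilon$ and $F_\varepsilon$ with $\operatorname{cap}E_\varepsilon<\varepsilon$ and $\operatorname{cap}h(F_\varepsilon)<\varepsilon$. Necessity follows from outer regularity of capacity, by shrinking an open cover to a closed one. For sufficiency, take $E=\limsup E_{\varepsilon_l}$ with $\varepsilon_l\to0$ rapidly. For each fixed $\varepsilon$ the condition is open in $h$.

*The set $Y$ is dense.* Fix a curve $\Gamma$ with log-singular welding, and let $\phi\in X$. By the Schoenflies theorem, an orientation-preserving homeomorphism of the sphere maps $\Gamma$ onto $\phi(\mathbb T)$. Approximate it uniformly by diffeomorphisms. The weldings of the images of $\Gamma$ differ from that of $\Gamma$ by composition with quasisymmetric maps. These maps are bi-Hölder and so preserve sets of zero capacity. The new weldings are therefore log-singular, and by Radó's theorem the corresponding Riemann maps, suitably normalized, tend to $\phi$.

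Let $\psi_\phi$ be the modulus of continuity of $\phi$. For each $l$, the set of $\phi\in X$ with $\psi_\phi(t)<\sqrt t$ for some $t<1/l$ is open. It is dense because it contains all dilations $\phi(r\,\cdot)$ with $0<r<1$. By Baire's theorem, some $\phi\in Y$ satisfies $\psi_\phi(t)<\sqrt t$ for arbitrarily small $t$. For each such $t$, the interval $[t^2,t]$ contributes at least $\frac1{16}\log(1/t)$ to the integral in (JM$_2$). So that integral diverges. $\blacksquare$

We do not determine exactly which moduli force removability among the irregular ones for which $\psi$ satisfies (JM$_2$) but $\psi^*$ does not.
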